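\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{^{\mathsf T}}

\begin{document}

\title{Edge coloring in almost single-exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the chromatic index of a simple graph on $n$ vertices can be computed deterministically in time $2^{n^{1+o(1)}}$ and polynomial space. In previously published bounds the worst-case exponent is $n^{2-o(1)}$. Our algorithm first compresses the input, in polynomial time, to $n^{1+o(1)}$ edges and a list of parity conditions.

The compression rests on a completion theorem: the edges inside a suitable weakly expanding part of a regular graph of even order have no influence on whether the graph is colorable. In particular, every regular graph of even order with edge expansion at least a fixed power of $\log n$ has a 1-factorization.
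\end{abstract}

\maketitle

\section{Introduction}

Vertex coloring, Hamiltonian cycle, and most other classical hard problems on graphs can be solved in time $2^{O(n)}$, where $n$ is the number of vertices. Edge coloring has been the conspicuous exception. A solution has one entry for every edge, and the known algorithms pay for nearly all of them, so that their worst-case exponent is $n^{2-o(1)}$.

We bring this exponent down to $n^{1+o(1)}$. The reason is combinatorial. All but $n^{1+o(1)}$ edges of a regular graph lie in well-connected parts that constrain the rest of a coloring only through parity. These parts can be found quickly and deleted.

Graphs are simple unless they are called multigraphs, and multigraphs have no loops. We write $m$ for the number of edges and $\Delta$ for the maximum degree, and put $\psi=\sqrt{\log n\,\log\log n}$. All edge colorings are proper unless we say otherwise.

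\subsection{Computing the chromatic index}
The \emph{chromatic index} is the least number of colors in an edge coloring. It equals $\Delta$ or $\Delta+1$ \cite{Vizing}, and deciding which is NP-complete \cite{Holyer}.

\begin{Thm}\label{thm:time}
The chromatic index of an $n$-vertex graph can be computed by a deterministic algorithm in time $2^{n\cdot 2^{O(\psi)}}=2^{n^{1+o(1)}}$ and polynomial space.
\end{Thm}

We prove this in \S\ref{sec:alg}. Holyer's reduction \cite{Holyer} has linear size, so time $2^{O(n^{1-\epsilon})}$ would give time $2^{O(N^{1-\epsilon})}$ for 3-SAT with $N$ clauses. That is far beyond the recent refutations of the exponential time hypothesis \cite{Claude,OpenAI}, which we do not use. We fall short of the bound $2^{O(n)}$, and our algorithm returns the chromatic index rather than a coloring.

\subsubsection*{Previous work}
The exact complexity of edge coloring was posed as an open problem by Kowalik \cite{Kowalik} and again by Bj\"orklund, Husfeldt, Kaski, and Koivisto \cite{BHKK}. Kulikov and Mihajlin \cite{KM} record that even $2^{o(n^2)}$ was unknown. Table~1 lists the general bounds. Its fourth row follows from the new algorithm for covering by triples \cite{KKN}, since a $\Delta$-edge-coloring of a regular graph is a cover of $3m$ elements by $m$ triples $\{uv,(u,c),(v,c)\}$. Polynomial-time algorithms are known for regular graphs whose degree exceeds a certain constant fraction of $n$ \cite{CFS}.

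\begin{table}[htb]\small
\begin{tabular}{lll}\toprule
\multicolumn{3}{l}{Table 1. Chromatic index, up to polynomial factors}\\\midrule
$2^m$ & & Bj\"orklund, Husfeldt, Koivisto \cite{BHK}\\
$2^{m-n/2}$ & randomized, regular & Bj\"orklund \emph{et al.} \cite{BHKK}\\
$2^{m-3n/5}$ & randomized & Akmal and Koana \cite{AK}\\
$2^{O(m\log\log m/\sqrt{\log m})}$ & regular & via Koana, Kumabe, Nederlof \cite{KKN}\\
$2^{n^{1+o(1)}}$ & & \emph{Theorem \ref{thm:time}}\\\bottomrule
\end{tabular}
\end{table}

\subsection{Compressing an instance}
The only exponential step of our algorithm is an exhaustive search on the output of the following reduction.

\begin{Thm}\label{thm:compress}
Given an $n$-vertex graph $G$, one can compute in deterministic polynomial time a graph $F$ with $n\cdot2^{O(\psi)}$ vertices and edges, and disjoint vertex sets $I_1,\ldots,I_q$ of $F$, with the following property. The graph $G$ has a $\Delta$-edge-coloring if and only if $F$ has a $\Delta$-edge-coloring in which every color is missing at an even number of vertices of every $I_i$.
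\end{Thm}

This too is proved in \S\ref{sec:alg}.

\subsubsection*{Previous work}
Nearby problems behave differently. Vertex 4-coloring and Hamiltonian cycle cannot be compressed to $O(n^{2-\epsilon})$ bits unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$ \cite{JP}. For \emph{list} edge coloring, Kowalik and Soca{\l}a \cite{KS} encode a formula of size $N$ in a graph with $O(\sqrt N)$ vertices.

\subsection{Completing a coloring}
A graph with at least two vertices is an \emph{$L$-expander} if at least $L|S|$ edges leave every set $S$ of at most half of its vertices. A vertex set $I$ in a $\Delta$-regular multigraph $G$ is an \emph{$(L,\delta)$-core} if
\begin{itemize}
\item[(a)] no edge that meets $I$ has a parallel copy;
\item[(b)] $G[I]$ is an $L$-expander with minimum degree at least $\Delta/4$; and
\item[(c)] every vertex of $I$ has at most $\Delta/L$ neighbors that have fewer than $\delta\Delta$ neighbors in $I$.
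\end{itemize}

\begin{Thm}\label{thm:core}
There is a constant $a$ such that the following holds for all large $n$. Let $L=\lceil\log_2n\rceil^a$, $0<\delta\le1/L$, and $\Delta\ge\delta^{-20}$. Let $G$ be a $\Delta$-regular multigraph with an even number, at most $n$, of vertices, and let $I$ be an $(L,\delta)$-core. If $G-E(G[I])$ has a $\Delta$-edge-coloring, then so does $G$.
\end{Thm}

The proof occupies \S\S\ref{sec:kempe}--\ref{sec:polar}. It changes the given coloring, which in general does not extend as it stands. The case $I=V(G)$, $\delta=1/L$ is worth stating separately.

\begin{Cor}
Every regular $L^{20}$-expander of large even order $n$ has a 1-factorization.
\end{Cor}

\subsubsection*{Previous work}
Regular graphs of large even order have a 1-factorization when $\Delta\ge n/2$ \cite{CKLOT}. Ferber and Jain \cite{FJ} proved the same when the nontrivial eigenvalues have absolute value at most $\Delta^{1-\epsilon}$. Their theorem covers large constant degrees, which ours does not, but it requires edge expansion about $\Delta/2$. For the algorithm it is essential that polylogarithmic expansion suffices and that the rest of the graph is arbitrary.

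\subsection{Methods}
Our aim is to split the uncolored edges into regular bipartite graphs, each with its own set of colors, and to finish by K\H{o}nig's theorem, as in \cite{FJ}. The difficulty is that a vertex of the core may have lost three quarters of its colors to the outside, and different vertices have lost different colors.

We control the outside only by exchanging colors along Kempe chains. Exchanges chosen by vector balancing \cite{BDGL} make the missing colors look random. Combined with Vizing's recoloring argument, this lets us shrink the uncolored subgraph (\S\ref{sec:kempe}). The central step is the opposite of randomization. We split the colors repeatedly into halves, with biased exchanges, until most vertices miss almost all or almost none of the colors in each class (\S\ref{sec:polar}). The analysis borrows from Ar{\i}kan's channel polarization \cite{Arikan}. What remains is the case in which every vertex has lost very few colors. We treat it in stages of geometrically decreasing size, in the manner of iterative absorption \cite{KO} (\S\ref{sec:thin}).

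Since the expansion may be tiny compared with the degree, all errors must be measured against the cuts of the core. We reduce these to a small family by fingerprints, following Kleitman and Winston \cite{KW} and Sapozhenko \cite{Sap} (\S\ref{sec:typical}).

\section{Random Exchanges along Kempe Chains}\label{sec:kempe}

Here we develop the two recoloring lemmas behind Theorem~\ref{thm:core}.

\subsection{Preliminaries on parameters and probability}
Let $n$ be large and $\ell=\lceil\log_2n\rceil$. Apart from $\delta$, and from $\theta$ and $k$ in Lemma~\ref{lem:shrink}, every density, error bound, and similar parameter lies between $\ell^{-O(1)}$ and $\ell^{O(1)}$, with exponents independent of $a$. We choose $a$ last. Thus $L$ exceeds any fixed power of these parameters, and the same holds for $L/\ell^{O(1)}$. We may therefore apply statements about $L$-expanders to graphs with expansion $L/\ell^{O(1)}$.

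An event holds \emph{with high probability} if it fails with probability $n^{-\omega(1)}$. A random vector $Y$ is \emph{$\Lambda$-subgaussian} if $\E e^{\langle u,Y\rangle}\le e^{\Lambda\|u\|^2/2}$ for all $u$. It then has mean zero, and $\Pr(|\langle u,Y\rangle|\ge x)\le2e^{-x^2/(2\Lambda\|u\|^2)}$. Unmarked norms are Euclidean or operator norms.

\begin{Lem}[Bansal--Dadush--Garg--Lovett \cite{BDGL}]\label{lem:gs}
Given vectors $v_1,\ldots,v_k$ of norm $O(1)$ and a starting point $x\in[-1,1]^k$, there is a random $y\in\{-1,1\}^k$ such that $\sum_i(y_i-x_i)v_i$ is $O(1)$-subgaussian.
\end{Lem}

\subsection{Frames, chains, and units}
A \emph{frame} is a pair $(G,H)$, where $G$ is a $D$-regular multigraph with an even number, at most $n$, of vertices, and $H$ is a subgraph such that no edge of $G$ meeting $V=V(H)$ has a parallel copy. An \emph{outer coloring} is a $D$-edge-coloring of $G-E(H)$. Given one, let $P(v)$ be the set of colors missing at $v$, and let $V_c=\{v:c\in P(v)\}\subseteq V$. Then $|P(v)|=\deg_H(v)$, and $|V_c|$ is even. Put
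\[
p(v)=\deg_H(v)/D .
\]

Fix two colors $c,c'$. The edges with these colors form cycles and paths. The paths are the \emph{chains}, and their ends are exactly the vertices of $V_c\triangle V_{c'}$. For a chain $U$, let $a_U\in\R^V$ be the restriction of $\one_{V_c}-\one_{V_{c'}}$ to its two ends. Exchanging the colors on $U$ subtracts $a_U$ from $\one_{V_c}$ and adds it to $\one_{V_{c'}}$.

If $H$ is bipartite, let $\sigma(v)=\pm1$ indicate the side of $v$, and write
\[
b[S]=\sum_{v\in S}\sigma(v)b(v)\qquad(b\in\R^V,\ S\subseteq V).
\]
A set $X$ is \emph{balanced} if $\one_X[V]=0$, and an outer coloring is \emph{level} if every $V_c$ is balanced. Any outer coloring can be made level. Indeed, the numbers $\one_{V_c}[V]$ are even and sum to zero. If the one for $c$ is positive and the one for $c'$ is negative, then some chain has $a_U[V]=2$, and exchanging it moves both towards zero.

In a level coloring, the chains of $c,c'$ with $a_U[V]=2$ are as numerous as those with $a_U[V]=-2$. Pair them off. A \emph{unit} is such a pair, with the sum of the two vectors as its $a_U$, or a single chain with $a_U[V]=0$. Exchanging a unit keeps the coloring level. If $H$ is not bipartite, the units are simply the chains. In either case the vectors $a_U$ of the units have disjoint supports of size at most four. Exchanging the units with $y_U=-1$ and keeping those with $y_U=1$ turns $\one_{V_c}$ and $\one_{V_{c'}}$ into
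\begin{equation}\label{eq:swap}
\tfrac12(\one_{V_c}+\one_{V_{c'}})\pm\tfrac12\sum_Uy_Ua_U .
\end{equation}

\subsection{Mixing the missing colors}

\begin{Lem}[Mixing]\label{lem:mix}
Suppose that $(G,H)$ has an outer coloring. Let $J$ be a matrix whose columns are indexed by $V$ and have norm $O(1)$. There is a random outer coloring, level if $H$ is bipartite, such that with $Z_c=\one_{V_c}-p$ the concatenated vector $(JZ_c)_c$ is $O(1)$-subgaussian.
\end{Lem}
\begin{proof}
Make the coloring level if $H$ is bipartite. Run cyclically through all pairs of colors for $N$ steps. At each step choose the signs $y_U$ by Lemma~\ref{lem:gs}, applied to the vectors $Ja_U$ with starting point $0$. Let $Z^i$ be the matrix with columns $Z_c$ after $i$ steps.

Take any matrix $\Theta=\Theta^N$ of the same shape as $JZ^N$. If step $i$ uses the pair $c,c'$, obtain $\Theta^{i-1}$ from $\Theta^i$ by replacing columns $c$ and $c'$ with their average. By \eqref{eq:swap},
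\[
\langle\Theta^i,JZ^i\rangle-\langle\Theta^{i-1},JZ^{i-1}\rangle
=\tfrac12\Bigl\langle\Theta^i_c-\Theta^i_{c'},\sum_Uy_UJa_U\Bigr\rangle .
\]
Given the past, this is subgaussian with parameter
\[
O(\|\Theta^i_c-\Theta^i_{c'}\|^2)=O(\|\Theta^i\|^2-\|\Theta^{i-1}\|^2),
\]
in Frobenius norms. These parameters sum to $O(\|\Theta\|^2)$. As $N\to\infty$, the columns of $\Theta^0$ tend to a common limit. The rows of $Z^0$ sum to zero, so $\langle\Theta^0,JZ^0\rangle\to0$. There are finitely many colorings, so a subsequence of the distributions converges, and the limit is as required.
\end{proof}

\subsection{Shrinking the uncolored subgraph}

\begin{Lem}[Shrinking]\label{lem:shrink}
Let $\theta\le1/\ell$ and $D\ge\theta^{-8}$. Let $H'\subseteq H$ have vertex set $T$ and minimum degree at least $\theta D$. For a vertex $z$ of $G$, let its \emph{reach} $r(z)$ be its number of $G$-neighbors in $T$. Suppose that for some $h$ every vertex of $V$ has reach at least $\theta D+4h$ and has at most $h$ neighbors in $G$ of reach less than $\theta D$. If $(G,H)$ has an outer coloring, then so does $(G,H')$.
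\end{Lem}
\begin{proof}
Take an edge-minimal $F$ with $H'\subseteq F\subseteq H$ such that $(G,F)$ has an outer coloring. Suppose that $xy\in E(F)\setminus E(H')$. A vertex $z$ of reach at least $\theta D$ is \emph{open} if at least half of its edges to $T$ lie in $F$, and \emph{closed} otherwise. For closed $z$, let $Y(z)\subseteq T$ be the set of ends of its edges to $T$ outside $F$, so $|Y(z)|\ge r(z)/2$.

Put $k=\lceil\theta^{-5}\rceil$. By Lemma~\ref{lem:mix} with $J$ the identity, $(G,F)$ has an outer coloring such that
\begin{itemize}
\item[(i)] for closed $z$, every color is missing at $\theta^2D/4$ or more vertices of $Y(z)$;
\item[(ii)] for every set $X$ of at least $\theta^2D/4$ colors, fewer than $k$ vertices $v\in T$ have $|P(v)\cap X|<\theta|X|/2$.
\end{itemize}
Indeed, (i) fails for a given vertex and color with probability $e^{-\Omega(\theta^3D)}$. Property (ii) fails for a given $X$ and $k$ given vertices with probability $e^{-\Omega(\theta^4Dk)}$, and there are at most $2^Dn^k$ choices. Fix this coloring.

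For closed $z$ and $v\in Y(z)$, let $\phi_z(v)$ be the color of $zv$. Call $zv$ \emph{loose} if $P(v)$ contains at least $2k$ colors of $\phi_z(Y(z))$. By (ii), all but $k$ of these edges are loose. Let $Q(z)$ be the set of colors of the loose edges at $z$ if $z$ is closed, and let $Q(z)=P(z)$ if $z$ is open. In both cases $|Q(z)|\ge r(z)/4$. We can \emph{free} a color of $Q(z)$ at $z$ by uncoloring at most one loose edge.

An uncolored loose edge $zv$ can be repaired, provided that only $O(1)$ edges at $z$ and $O(1)$ entries of the sets $P(\cdot)$ have changed. To see this, let $\alpha$ be a color now missing at $z$. Let $X$ consist of the colors $\phi_z(v_2)$ with $\alpha\in P(v_2)$; by (i), property (ii) applies to $X$. Among the $2k$ vertices $v_1$ with $\phi_z(v_1)\in P(v)$, more than $k$ miss at least $\theta|X|/2$ colors of $X$. So we can choose $v_1,v_2$, distinct from $v$ and unaffected by the changes, such that $\phi_z(v_1)$ is missing at $v$, $\phi_z(v_2)$ is missing at $v_1$, and $\alpha$ is missing at $v_2$. Give $zv$, $zv_1$, $zv_2$ these three colors, in this order.

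Now we color $xy$. If some color of $Q(y)$ is missing at $x$, free it at $y$, use it on $xy$, and repair. Otherwise every color of $Q(y)$ appears on an edge $xz$, and at least $\theta D/4$ of these vertices $z$ have reach at least $\theta D$. Each of their sets $Q(z)$, with the color of $xz$ removed, has size at least $\theta D/5$. Hence two of these sets, those of $z$ and $z'$ say, share a color $\alpha$. Free $\alpha$ at $z$ and $z'$.

If $\alpha$ is not missing at $x$, take a color $\beta$ that is, and exchange $\alpha$ and $\beta$ on the maximal path in these colors that starts at $x$. This path contains at most one of $z,z'$, since both miss $\alpha$. So we may assume that $\alpha$ is now missing at both $x$ and $z$. Recolor $xz$ with $\alpha$. Its old color lies in $Q(y)\setminus\{\alpha,\beta\}$; free this color at $y$ and use it on $xy$. Finally repair the at most three uncolored loose edges. This contradicts the minimality of $F$.
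\end{proof}

\section{Typical Vertex Sets in Weak Expanders}\label{sec:typical}

We next show that random-looking vertex sets inherit the cuts of an expander and carry regular factors. Throughout, $H$ is a bipartite $L$-expander on $V$ with all degrees in $[D/8,D]$. In particular $D\ge L$.

\subsection{Flows and edge sampling}
Let $\nabla S$ be the set of edges of $H$ leaving $S$, and put $e(S)=|\nabla S|$ and $t(S)=e(S)/D$. We write $e_\Gamma(S)$ for the cut size in a graph $\Gamma$, and $e_X(S)$ when $\Gamma=H[X]$. For a function $z$ on edges, let $\partial z(v)$ be its sum over the edges at $v$. Note that $\partial z[S]$ is a signed sum of $z$ over the cut of $S$.

\begin{Lem}\label{lem:flow}
Let $\Gamma$ be a bipartite graph with at most $n$ vertices.
\begin{itemize}
\item[(a)] If $|b[S]|\le u\,e_\Gamma(S)$ for all $S$, then $b=\partial z$ for some $z$ with $\|z\|_\infty\le u$.
\item[(b)] If $f$ is integral and $|(f-\frac12\deg_\Gamma)[S]|\le\frac12e_\Gamma(S)$ for all $S$, then $f$ is the degree vector of a subgraph of $\Gamma$.
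\item[(c)] Let $\Gamma$ be $d$-edge-connected. Select edges independently with probabilities at most $\alpha$, and let $\zeta\le1$ satisfy $\zeta^2\alpha d\ge\ell^3$. With high probability, for all $S$, the signed and unsigned numbers of selected edges in the cut of $S$ are within $\zeta\alpha\,e_\Gamma(S)$ of their means.
\end{itemize}
\end{Lem}
\begin{proof}
Part (a) is Gale's feasibility theorem for flows \cite{Gale}. For (b), apply (a) with $u=\frac12$ and use the integrality of flows. Part (c) is Karger's argument \cite{Karger}. There are $n^{O(j)}$ cuts of size at most $jd$, and by Bernstein's inequality each cut fails with probability at most $4e^{-\zeta^2\alpha e_\Gamma(S)/3}$.
\end{proof}

\subsection{Tests}
For an edge $uv$ put $w(uv)=1/(Dp(u)p(v))\in[1/D,64/D]$, and let $w=0$ on nonedges. A \emph{test set} is a set of the form
\[
S=\Bigl\{v:\sum_{u\in F}w(uv)\ge x\Bigr\},\qquad\emptyset\ne F\subseteq V,\quad x\in\R,
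\]
that satisfies $|S|\le|V|/2$ and $t(S)\ge\sqrt L\,|F|$. Each $F$ yields at most $n+1$ sets, so
\begin{equation}\label{eq:union}
\sum_{\text{test sets }S}e^{-t(S)/L^{1/3}}=n^{-\omega(1)} .
\end{equation}
Let $\|b\|_*$ be the maximum of $\|b\|_\infty$ and of $|b[S]|/t(S)$ over all test sets $S$.

A \emph{test weight} is the indicator of a neighborhood in $H$, or the vector $\partial\one_{\nabla S}/D$ for a test set $S$. Its entries lie in $[0,1]$, and their sum is at least $D/8$ or equals $2t(S)$, respectively. A nonnegative vector is \emph{$\mu$-light} if its average under every test weight is at most $\mu$.

\subsection{Typical vectors and quiet noise}
For $\xi\in\R^V$ define the edge function $x_\xi(uv)=w(uv)\xi(u)\xi(v)$. For $\tau\le1$, call $\xi$ \emph{$(\tau,\mu)$-typical} if
\begin{itemize}
\item[(T1)] $|\sum_vw(uv)\xi(v)-\tau|\le\mu$ for every $u\in V$;
\item[(T2)] $\sum_{e\in\nabla S}x_\xi(e)\ge(\tau^2-\mu)t(S)$ for every test set $S$; and
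\item[(T3)] $|(\partial x_\xi-\tau\xi)[S]|\le\mu t(S)$ for every test set $S$.
\end{itemize}
A set is typical if its indicator is. The vector $\tau p$ is $(\tau,0)$-typical. A typical $\xi\in[0,1]^V$ has $\|\partial x_\xi-\tau\xi\|_*\le\mu$.

Let $Af(v)$ be the average of $f$ over the neighbors of $v$, and define $J_H\eta=(\eta,\sqrt D\,A\T\eta)$. The columns of $J_H$ have norm $O(1)$, and $\|J_H\|^2=O(D)$. A random vector $\eta$ is \emph{$\Lambda$-quiet} if $J_H\eta$ is $\Lambda$-subgaussian.

\begin{Lem}[Stability]\label{lem:stable}
Let $\xi$ be $(\tau,\mu)$-typical with entries $O(1)$.
\begin{itemize}
\item[(a)] Let $\eta$ be $\Lambda$-quiet. With high probability, $\xi+\eta$ is $(\tau,2\mu)$-typical, $|\eta[S]|\le\mu t(S)$ for all test sets, and $\eta$ has average in $[-\mu,\mu]$ under all test weights.
\item[(b)] Let $\xi'$ have entries $O(1)$, and let $|\xi-\xi'|$ be $\mu$-light. Then $\xi'$ satisfies \textup{(T1)} and \textup{(T2)} with error $O(\mu)$. If also $|(\xi-\xi')[S]|\le\mu t(S)$ for all test sets, then $\xi'$ is $(\tau,O(\mu))$-typical.
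\end{itemize}
\end{Lem}
\begin{proof}
Part (b) follows from the definitions, since $w=O(1/D)$ and the quadratic terms in (T2) and (T3) are sums over $\nabla S$.

For (a), the conditions on neighborhoods are linear forms in $\eta$ with subgaussian parameter $O(\Lambda/D)$. Fix a test set $S$ and let $t=t(S)$. The terms of $x_{\xi+\eta}$ that are linear in $\eta$, summed over $\nabla S$ with or without signs, have coefficients $O(1)$ of total size $O(t)$. Their parameter is therefore $O(\Lambda t)$, and the same holds for the test weight of $S$. With $f=\sigma\one_S$ we have
\[
\eta[S]=\bigl\langle J_H\eta,\ (f+Af,\,-f/\sqrt D)\bigr\rangle .
\]
Here $|f(v)+Af(v)|$ is the fraction of the edges at $v$ that lie in $\nabla S$, so $\|f+Af\|^2\le16t$. Also $\|f\|^2/D\le t/L$ by expansion. Thus $\eta[S]$ has parameter $O(\Lambda t)$ as well.

The quadratic terms have the form $\eta\T B\eta$, where $B$ is symmetric and has entries $O(1/D)$ supported on $\nabla S$. Hence $\|B\|=O(1)$, and $B$ has rank at most $2|S|$. The matrix $|B|=(B^2)^{1/2}$ thus has trace $O(\sqrt{|S|e(S)}/D)=O(t/\sqrt L)$. The tail bound of Hsu, Kakade, and Zhang \cite{HKZ} for $\Lambda$-subgaussian vectors gives
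\[
\Pr\bigl(\eta\T|B|\eta>\Lambda(2\operatorname{tr}|B|+3\|B\|u)\bigr)\le e^{-u}.
\]
Take $u=t/L^{1/3}$. Every error is then $O(\Lambda L^{-1/6}t)$, except with probability $O(e^{-u})$, and \eqref{eq:union} finishes the proof.
\end{proof}

\subsection{From test sets to all cuts}

\begin{Lem}[Cuts]\label{lem:cuts}
Let $\xi\in[0,1]^V$ satisfy \textup{(T1)} and \textup{(T2)} with $\mu\le\tau^2/100$, and let $X$ be its support. Then every vertex of $V$ has $\Omega(\tau D)$ neighbors in $X$, and $H[X]$ is an $\Omega(\tau^3L)$-expander with edge connectivity $\Omega(\tau D)$. Moreover, if $b$ is supported on $X$ and $b[V]=0$, then
\[
|b[S]|=O(\tau^{-3})\,\|b\|_*\,e_X(S)/D\qquad\text{for all }S\subseteq X .
\]
\end{Lem}
\begin{proof}
The degree bound follows from (T1). Let $S\subseteq X$ be nonempty and proper, and put $f_S(v)=\sum_{u\in S}w(uv)\xi(u)$. By (T1), the sets $\{f_S>0.55\tau\}$ and $\{f_{X\setminus S}>0.55\tau\}$ are disjoint. Replacing $S$ by $X\setminus S$ if necessary, assume that the first has size at most $|V|/2$. Write $e=e_X(S)$. We prove the bound on $b[S]$ and that $e=\Omega(\tau^3L|S|)$. Both are immediate if $e\ge\tau D|S|/800$, so assume otherwise.

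Put each $u\in S$ into $F$ with probability $q\xi(u)$, where $q=\ell^2/(\tau D)$. By the inequalities of Markov and Chernoff, for some outcome $|F|\le2q|S|$ and $q^{-1}\sum_{u\in F}w(uv)$ differs from $f_S(v)$ by less than $\tau/20$ for all $v$. Let $\hat S$ be the set where this quantity is at least $0.6\tau$. Then $|\hat S|\le|V|/2$.

A vertex of $S\setminus\hat S$ has $f_{X\setminus S}\ge\tau/3$, and a vertex of $(\hat S\cap X)\setminus S$ has $f_S\ge\tau/3$. Each therefore meets at least $\tau D/200$ of the $e$ cut edges. Hence
\[
|S\triangle(\hat S\cap X)|\le400e/(\tau D)\le|S|/2 .
\]
It follows that $t(\hat S)\ge L|S|/(2D)\ge\sqrt L\,|F|$, so $\hat S$ is a test set. By (T2),
\[
\tfrac12\tau^2t(\hat S)\le(64/D)\,e_X(\hat S\cap X)\le(64/D)(e+400e/\tau).
\]
Thus $t(\hat S)=O(\tau^{-3}e/D)$. This gives $e=\Omega(\tau^3L|S|)$, and
\[
|b[S]|\le\|b\|_*\bigl(t(\hat S)+400e/(\tau D)\bigr)=O(\tau^{-3})\|b\|_*\,e/D.
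\]
Finally, a simple 1-expander of minimum degree $d$ has edge connectivity at least $d/2$.
\end{proof}

\begin{Lem}[Regular factors]\label{lem:factor}
Let $X$ be balanced and $(\tau,\mu)$-typical with $\mu=o(\tau^3)$, and let $k$ be an integer with $\ell^4\le k\le\ell^{O(1)}$. Select each edge $e$ of $H[X]$ independently with probability $2kw(e)/\tau$. With high probability the selected edges contain a $k$-regular graph on $X$, and hence a perfect matching of $X$.
\end{Lem}
\begin{proof}
The vector $b=k\one_X-(k/\tau)\partial x_{\one_X}$ has $\|b\|_*\le k\mu/\tau$. By Lemma~\ref{lem:cuts}, $|b[S]|=o(k/(\tau D))\,e_X(S)$. The selection probabilities are $\Theta(k/(\tau D))$, so by Lemma~\ref{lem:flow}(c) the selected graph satisfies the condition of Lemma~\ref{lem:flow}(b) with $f=k\one_X$.
\end{proof}

\section{Completion across a Thin Boundary}\label{sec:thin}

Our goal in this section is the following statement, to which Theorem~\ref{thm:core} will be reduced.

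\begin{Prop}\label{prop:thin}
Let $(G,H)$ be a frame with an outer coloring, where $H$ is a bipartite $L$-expander of minimum degree at least $(1-\ell^{-250})D$. Then $G$ has a $D$-edge-coloring.
\end{Prop}

\subsection{A common vertex set for a group of colors}

\begin{Lem}\label{lem:group}
Let $H$ be a bipartite $L$-expander with degrees in $[(1-\rho)D,D]$. Let $\gamma$ be a set of $g$ colors, and let $\tau\le1/\ell$ and $\mu=g\rho\le\tau^5$. For $c\in\gamma$ let $V_c$ be a random balanced set with $\one_{V_c}=p+\epsilon+Z_c$, where $Z_c$ is $O(1)$-quiet and $\epsilon$ is a fixed vector with $\|\epsilon\|_\infty\le\sqrt L/D$. With high probability the sets $V_c$ admit a random balanced set $X\subseteq\bigcap_cV_c$ with the following properties.
\begin{itemize}
\item[(a)] With high probability, $X$ is $(1-\tau,O(\mu))$-typical, every $V_c\setminus X$ is $(\tau,O(\mu))$-typical, $\one_{V\setminus X}$ is $O(\tau)$-light, and $|(\one_X-p)[S]|=O(\tau)t(S)$ for all test sets.
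\item[(b)] A vertex of $\bigcap_cV_c$ lies outside $X$ with probability $O(\tau)$, and two adjacent such vertices both do so with probability $O(\tau^2)$.
\end{itemize}
\end{Lem}
\begin{proof}
Expansion gives $\|\epsilon\|_*\le L^{-1/2}$. By Lemma~\ref{lem:stable}(a) we may assume that every $\tau p+Z_c$ is $(\tau,\mu)$-typical and every $\one_{V\setminus V_c}$ is $O(\rho)$-light. Then $B=V\setminus\bigcap_cV_c$ has an $O(\mu)$-light indicator.

Let each $u\in B$ spread the amount $(1-\tau)p(u)$ evenly over its edges to $V\setminus B$, and call the resulting edge function $y$. Its values are $O(1/D)$. So $\partial y=O(\mu)$ outside $B$, the vector $\partial y$ is $O(\mu)$-light, and $|\partial y[S]|=O(\mu)t(S)$ for test sets. The vector
\[
\xi=(1-\tau)p-\partial y
\]
vanishes on $B$, lies in $[1-2\tau,1]$ elsewhere, and has $\xi[V]=0$. By Lemma~\ref{lem:stable}(b), it is $(1-\tau,O(\mu))$-typical, and $\one_{V_c}-\xi=\tau p+Z_c+\epsilon+\partial y$ is $(\tau,O(\mu))$-typical.

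Round $\xi$ to an indicator $\xi+\eta$ by Lemma~\ref{lem:gs}, using the vectors $(J_H\one_{\{v\}},\sigma(v))$ and treating the two sides of $H$ independently. Then $\eta$ is $O(1)$-quiet, each $v$ is selected with probability $\xi(v)$, and $|\eta[V]|\le\ell$ with high probability. Obtain $X$ by deleting the surplus, uniformly at random, from the larger side of the selected set. This gives (b). Part (a) follows from Lemma~\ref{lem:stable} and $|p[S]|\le t(S)$; the deletion of $\ell$ vertices is negligible because $t(S)\ge\sqrt L$ and $D\ge L$.
\end{proof}

\subsection{Clearing the last colors}
Put $g=\ell^4$, and choose $g_0\in[\ell^{40},\ell^{40}+g)$ with $g_0\equiv D\pmod g$. Designate $g_0$ colors as \emph{last}. Apply Lemma~\ref{lem:mix} with $J_H$, and then Lemma~\ref{lem:group} to the last colors with $\tau_0=\ell^{-40}$. Call the resulting set $X_0$.

By Lemma~\ref{lem:factor}, applied to disjoint random edge sets, the sets $V_c\setminus X_0$ for the last colors have edge-disjoint perfect matchings. Color these matchings accordingly. Each last color is now missing exactly on $X_0$. The same lemma gives a $g_0$-regular spanning subgraph $R$ of $H_0=H[X_0]$. By Lemma~\ref{lem:cuts}, $H_0$ is an $\Omega(L)$-expander. By (T1), every vertex of $V$ has at least $(1-2\tau_0)D$ neighbors in $X_0$.

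Delete from $G$ the graph $R$ and all edges with last colors. The result is $(D-g_0)$-regular. In it, apply Lemma~\ref{lem:shrink} with $\theta=1/\ell$ and $h=\ell^{-250}D$ to shrink the uncolored subgraph to $H_0-R$, and then apply Lemma~\ref{lem:mix} with $J_{H_0}$. Restoring the deleted edges, we obtain a random level outer coloring of $(G,H_0)$.

Lemma~\ref{lem:cuts} also applies to $\one_{X_0}-\partial x_{\one_{X_0}}/(1-\tau_0)$. Since $w/(1-\tau_0)=(1+O(\tau_0))/D$, it gives
\[
|(\one_{X_0}-\deg_{H_0}/D)[S]|=O(\tau_0)\,e_{X_0}(S)/D\qquad(S\subseteq X_0).
\]

From now on write $H$ for $H_0$ and $V$ for $X_0$, with $p$, $w$, and the tests redefined accordingly. The last colors are missing on all of $V$, and
\begin{equation}\label{eq:full}
\|\one_V-p\|_*=o(1).
\end{equation}
Every other color has $\one_{V_c}=p+\epsilon+Z_c$, where $\|\epsilon\|_\infty=O(g_0/D)$ and $(J_HZ_c)_c$ is $O(1)$-subgaussian.

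\subsection{Groups and stages}
Choose integers $D=D_1>D_2>\cdots>D_{s+1}=g_0$, congruent modulo $g$, with $3/2\le D_i/D_{i+1}\le3$. Split the colors that are not last into \emph{groups} of size $g$, and assign $N_i=(D_i-D_{i+1})/g$ groups to \emph{stage} $i$. Apply Lemma~\ref{lem:group} with $\rho=2\tau_0$ and $\tau=\ell^{-5}$ to each group $\gamma$, independently given the coloring, to obtain sets $X_\gamma$.

With high probability, at most $3\tau_0gN_i+\ell\sqrt{gN_i}\le\tau^2N_i$ colors of stage $i$ are present at any vertex of $V$. Lemma~\ref{lem:group}(b) and Chernoff's inequality now give the following.
\begin{itemize}
\item[(i)] Every vertex lies outside $X_\gamma$ for $O(\tau N_i)$ groups of stage $i$.
\item[(ii)] Every edge has both ends outside $X_\gamma$ for $O(\tau^2D/g)$ groups in all.
\end{itemize}
Fix an outcome with these properties and those of Lemma~\ref{lem:group}(a).

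For $c\in\gamma$, offer each edge $e$ inside $V_c\setminus X_\gamma$ to $c$ with probability $2\ell^4w(e)/\tau$. By (ii), the probabilities for one edge sum to $O(1/\ell)$, so we can offer each edge to at most one color, independently over the edges. By Lemma~\ref{lem:factor}, every $c$ receives a perfect matching of $V_c\setminus X_\gamma$, which we color $c$. By Lemma~\ref{lem:flow}(c), the union $M$ of these matchings contains an $o(1)$ fraction of every cut of $H$ and of every cut of each $H[X_\gamma]$. Fix $M$. Then
\begin{equation}\label{eq:deg}
\deg_{H-M}=g_0\one_V+g\sum_\gamma\one_{X_\gamma}.
\end{equation}

It remains to find edge-disjoint $g$-regular graphs on the sets $X_\gamma$ inside $H-M$. By \eqref{eq:deg}, the remaining edges then form a $g_0$-regular graph on $V$. K\H{o}nig's theorem colors each of these bipartite graphs with its own colors.

\subsection{Sharing out the edges}
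Put $\kappa_i=D_i/(gN_i)\in[3/2,3]$. Independently for each edge of $H-M$, allot it to each group with probability $0.9g/D$, to the last colors with probability $0.9g_0/D$, and to nobody with the remaining probability $0.1$. An edge allotted to a group of stage $i$ is declared \emph{optional} or \emph{fixed} at random, so that the probability of being optional for this group is $(\kappa_i-1)g/(5D)$.

We process the stages in order. The \emph{backlog} $B_i$ consists of the edges that are still unused before stage $i$ and are allotted to nobody or to an earlier stage. Give each edge of $B_i$ to a uniformly random group $\gamma$ of stage $i$ among those whose set $X_\gamma$ contains both its ends. By (i), there are $(1-o(1))N_i$ choices. The graph for $\gamma$ will consist of its backlog edges, its fixed edges inside $X_\gamma$, and some of its optional edges inside $X_\gamma$.

Consequently $B_i\subseteq O_i$, where $O_1=B_1$ and, for $i>1$, the set $O_i$ consists of the edges allotted to a group of stage $i-1$ that are optional or not inside its set. Edges of $H-M$ belong to $O_i$ independently, with probabilities $\Theta(D_i/D)$. With high probability, for all $i$ and $\gamma$,
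\begin{itemize}
\item[(iii)] $O_i$ contains a $\Theta(D_i/D)$ fraction of every cut of $H[X_\gamma]$;
\item[(iv)] the edges of $O_i$ that meet $V\setminus X_\gamma$ number $o(D_i)$ at each vertex of $X_\gamma$, and $o(D_i)t(S)$ in the cut of each test set $S$.
\end{itemize}
Here (iii) follows from Lemma~\ref{lem:flow}(c), and (iv) follows from the lightness of $\one_{V\setminus X_\gamma}$, Chernoff's inequality, and \eqref{eq:union}.

The backlog depends on our earlier choices, but its degrees do not. Let $A_i$ be the set of edges allotted to the stages from $i$ on or to the last colors. By \eqref{eq:deg},
\[
\partial\one_{B_i}=g_0\one_V+g\sum_{\gamma\text{ in stages }\ge i}\one_{X_\gamma}-\partial\one_{A_i}.
\]
In the norm $\|\cdot\|_*$, the first two terms add up to $D_ip$ within $o(D_i)$, by \eqref{eq:full}, (i), and Lemma~\ref{lem:group}(a). By Lemma~\ref{lem:flow}(c), $\partial\one_{A_i}$ equals $0.9D_ip$ within $o(D_i)$. Hence
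\begin{equation}\label{eq:backlog}
\|\partial\one_{B_i}-D_ip/10\|_*=o(D_i).
\end{equation}

Fix a group $\gamma$ of stage $i$ and write $X=X_\gamma$. Let $z(e)$ be the probability that the backlog edge $e$ is given to $\gamma$. It is $(1+o(1))/N_i$ inside $X$ and zero otherwise. At the vertices of $X$ and on test sets, (iii) and (iv) allow us to replace $\partial z$ by $\partial\one_{B_i}/N_i$, and Lemma~\ref{lem:group}(a) allows us to replace $p$ by $\one_X$. So \eqref{eq:backlog} gives
\[
\|\partial z-(\kappa_ig/10)\one_X\|_*=o(g).
\]
For an edge $e$ inside $X$, let $z'(e)$ be the probability that it is fixed for $\gamma$ plus half the probability that it is optional for $\gamma$. Outside $M$ this equals $(1-\kappa_i/10)g/D$. Since $X$ is typical,
\[
\|\partial z'-(1-\kappa_i/10)g\one_X\|_*=o(g).
\]
Lemma~\ref{lem:cuts} now yields
\[
|(g\one_X-\partial z-\partial z')[S]|=o(g/D)\,e_X(S)\qquad(S\subseteq X).
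\]

Apply Lemma~\ref{lem:flow}(c) to the fixed and optional edges in $H[X]$. Apply it also to the backlog edges given to $\gamma$, in the graph $O_i\cap H[X]$, which is $\Omega(D_i)$-edge-connected by (iii). With high probability all deviations are $o(g/D)e_X(S)$, while the cut of $S$ has $\Omega(g/D)e_X(S)$ optional edges. By Lemma~\ref{lem:flow}(b), some optional edges complete the backlog and fixed edges to a $g$-regular graph on $X$. This proves Proposition~\ref{prop:thin}.

\section{Polarization of the Missing Colors}\label{sec:polar}

We now derive Theorem~\ref{thm:core} from Proposition~\ref{prop:thin}.

\subsection{Passing to a bipartite subgraph}
Let $H$ be the subgraph of $G[I]$ formed by a maximum cut, so $V=I$. It contains at least half of every cut of $G[I]$, since otherwise moving a set to the opposite sides would enlarge it. Thus $H$ is a bipartite $L/2$-expander with degrees in $[\Delta/8,\Delta]$. By Lemma~\ref{lem:shrink} with $\theta=\delta$ and $h=\Delta/L$, the frame $(G,H)$ has an outer coloring. We use the notation of \S\ref{sec:typical} with $D=\Delta$.

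\subsection{Biased exchanges}
For a set $C$ of colors, put $p_C(v)=|P(v)\cap C|/|C|$. The function $\Phi(x)=\sqrt{x(1-x)}$ measures how far such a density is from $0$ and $1$.

\begin{Lem}[Polarization]\label{lem:polar}
Let $\omega\le1/\ell$ and $r=\lceil2^{15}\ln(1/\omega)\rceil$. In a level outer coloring, let $B$ be a set of $2^rd$ colors, where $d\ge\Delta/\ell^{O(1)}$. Add to the test weights the indicators of any $n^2$ sets of size at least $L$. There is a random process that exchanges units with colors in $B$ and splits $B$ into $2^r$ sets of size $d$, such that for each of these sets $C$,
\begin{itemize}
\item[(a)] $p_C-p_B$ is $\ell^{O(1)}$-quiet; and
\item[(b)] with high probability, $\Phi(p_C)$ is $\omega$-light.
\end{itemize}
\end{Lem}
\begin{proof}
We halve the color sets $r$ times. Let $C$ be a current set and $s=\ell^2/\omega^2$. Pair up the colors of $C$, and let $m_v$ be the number of pairs with exactly one color in $P(v)$. Considering a random pairing shows that we can arrange $m_v\ge\frac12\Phi(p_C(v))^2|C|$ whenever $\Phi(p_C(v))^2\ge1/s$. One color of each pair goes to $C^+$ and the other to $C^-$. Let $U$ range over the units of all pairs. By \eqref{eq:swap}, the signs $y_U$ produce
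\[
p_{C^\pm}=p_C\pm|C|^{-1}\sum_Uy_Ua_U .
\]

Define the symmetric matrix $M=(16|C|)^{-1}\sum_Ua_Ua_U\T$. Then $M_{vv}=m_v/(16|C|)$, and the absolute values in row $v$ sum to at most $\frac14\min(p_C(v),1-p_C(v))$.

Each vertex picks an independent uniform sign $\lambda(v)$, indicating the half in which it prefers its missing colors. Following these preferences exactly could overload the small cuts of $H$, so we damp them. Put
\[
W=s^{-2}(J_HM)\T(J_HM),\qquad\lambda'=(\mathrm{Id}+W)^{-1}\lambda .
\]
The $v$th entry of $\lambda-\lambda'=W(\mathrm{Id}+W)^{-1}\lambda$ is a sum of independent signs with variance at most $W_{vv}=O(s^{-2})$. So $\|\lambda-\lambda'\|_\infty\le\ell/s$ with high probability. If this fails, reset $\lambda'$ to $0$. Given $\lambda'$, choose the $y_U$ independently with means $\langle a_U,\lambda'\rangle/16$. Then
\[
p_{C^\pm}-p_C=\pm(M\lambda'+\nu),
\]
where $\nu$ has conditional mean zero.

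For (a), note that $\|J_HM(\mathrm{Id}+W)^{-1}\|\le s/2$. Hence $M\lambda'$ is $s^2$-quiet. The reset does no harm, because it happens on an event invariant under $\lambda\mapsto-\lambda$. Next, $\sum_U\langle u,a_U\rangle^2\le2|C|\,\|u\|^2$ for all $u$. By Hoeffding's lemma, $\nu$ is conditionally $O(1/|C|)$-subgaussian, and thus $O(\Delta/d)$-quiet. The parameters add over the $r$ rounds.

For (b), put $h=M\lambda$ and fix $v$ with $x=p_C(v)$. The variable $h(v)$ is symmetric and has variance at least $M_{vv}^2$. On the range of $x+h(v)$ we have $\Phi''=-1/(4\Phi^3)\le-1/(8\Phi(x)^3)$. If $\Phi(x)^2\ge1/s$, then $M_{vv}\ge\Phi(x)^2/32$, and Taylor's formula gives
\[
\E\,\Phi(x+h(v))\le(1-2^{-14})\Phi(x).
\]
Let $\tilde\Phi=\max(\Phi,s^{-1/2})$, which is $\sqrt s$-Lipschitz. For every $x$ we obtain $\E\,\tilde\Phi(x+h(v))\le(1-2^{-14})\Phi(x)+3s^{-1/2}$.

Let $u$ be a test weight with total $t$, and consider $\sum_vu(v)\tilde\Phi(p_C(v)\pm h(v))$ as a function of $\lambda$. The absolute row and column sums of $M$ are at most $1$, so the squared effects of the individual signs sum to $O(st)$. By the bounded differences inequality, the function exceeds its mean by $t/\sqrt s$ with probability $e^{-\Omega(t/s^2)}$. By \eqref{eq:union}, with high probability this happens for no test weight.

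Finally, $\|M\lambda'+\nu-h\|_\infty=O(\ell/s)$ with high probability, and $|\Phi(x)-\Phi(x')|\le\sqrt{|x-x'|}$. So each round multiplies every test average of $\Phi$ by at most $1-2^{-14}$ and adds $O(\sqrt{\ell/s})=o(\omega)$. After $r$ rounds all averages are at most $\omega$.
\end{proof}

\subsection{The color classes}
Set
\[
\rho=\ell^{-251},\quad\mu=\rho^2,\quad\omega=\rho^3,\quad K_0=\ell^2/\mu^2,\quad K=2^rK_0,
\]
with $r$ as in Lemma~\ref{lem:polar}, and let $d=\lfloor(1-\rho)\Delta/K\rfloor$. Form $K_0$ disjoint \emph{batches} of $2^rd$ colors. Divide the other colors as evenly as possible into \emph{reserves} $R_1,\ldots,R_K$, each of size $\rho\Delta/K+O(1)$.

Apply Lemma~\ref{lem:mix} with $J_H$, and then permute the names of the colors uniformly at random. If $C$ is a batch or a reserve, then $p_C-p$ is $O(1/|C|)$-quiet, so $\|p_C-p\|_*\le\mu$ with high probability. For a vertex $z\notin V$ with at least $\delta\Delta$ neighbors in $V$, let $Y_{z,j}$ be the set of those joined to $z$ by a color of $R_j$. Thanks to the permutation, $|Y_{z,j}|\ge\delta|R_j|/2$ with high probability. Fix a coloring with these properties.

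Apply Lemma~\ref{lem:polar} independently to the batches, with the sets $Y_{z,j}$ as additional tests. This produces $K$ sets of $d$ colors. Let $\xi_j$ be the density vector of the $j$th set, let $C_j$ be the union of this set with $R_j$, and put
\[
T_j=\{v:\xi_j(v)\ge1-\rho\}.
\]

The following hold with high probability. By Lemma~\ref{lem:stable}, $\xi_j$ is $(1,O(\mu))$-typical. Since $|\xi_j-\one_{T_j}|\le\Phi(\xi_j)/\rho$, this difference is $\mu$-light. By Lemmas~\ref{lem:stable}(b) and~\ref{lem:cuts}, $H[T_j]$ is an $\Omega(L)$-expander with edge connectivity $\Omega(\Delta)$, and every vertex of $V$ has $\Omega(\Delta)$ neighbors in $T_j$. By quietness, $\xi_j$ has average at least $1/10$ on $Y_{z,j}$, so
\begin{equation}\label{eq:reach}
|Y_{z,j}\cap T_j|\ge\delta|R_j|/40 .
\end{equation}

We need one more property. The average of the covariance matrices of $\xi_1,\ldots,\xi_K$ has operator norm at most some $\Lambda=\ell^{O(1)}$. Call an edge $uv$ \emph{exceptional} if the $(u,v)$ entry of this average exceeds $\mu$ in absolute value. Every vertex meets at most $\Lambda^2/\mu^2$ exceptional edges. For any other edge $e$, the sum $\sum_jd\,x_{\xi_j}(e)$ has mean $Kd/\Delta+O(\mu)$. It consists of $K_0$ independent contributions of size $O(1/K_0)$, one from each batch. So with high probability
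\begin{equation}\label{eq:sum}
\sum_jd\,x_{\xi_j}(e)=Kd/\Delta+O(\mu).
\end{equation}
Fix an outcome with all these properties.

\subsection{Dividing the edges among the classes}
Let $f_j(v)=|P(v)\cap C_j|$. We partition $H$ into subgraphs $H_j$ with degree vectors $f_j$, first fractionally. Put
\[
x_j^0(e)=\begin{cases}|C_j|/\Delta&\text{if $e$ is exceptional,}\\ d\,x_{\xi_j}(e)+|R_j|/\Delta&\text{otherwise.}\end{cases}
\]
By \eqref{eq:sum}, $\sum_jx_j^0(e)=1+O(\mu)$. By typicality, $\|\partial x_j^0-f_j\|_*=O(\mu\Delta/K)$. The exceptional edges do not affect this estimate, since by expansion they form an $O(\Lambda^2/(\mu^2L))$ fraction of every cut.

The coloring is level, so $f_j[V]=0$. By Lemma~\ref{lem:cuts} with $\xi=p$ and Lemma~\ref{lem:flow}(a), we can change $x_j^0$ by $O(\mu/K)$ on each edge to obtain $x_j^1$ with $\partial x_j^1=f_j$. The function $z=\sum_jx_j^1-1$ has values $O(\mu)$ and satisfies $\partial z=0$. Hence the functions $x_j=x_j^1-z/K$ satisfy
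\[
\partial x_j=f_j,\qquad\sum_jx_j=1,\qquad x_j=x_j^0+O(\mu/K),\qquad\frac{\rho}{2K}\le x_j\le O(1/K).
\]

Let $\beta=\rho/(10K^2)$. Independently for each edge $e$, choose one of the following outcomes. For $j<K$, the edge is fixed for $j$ with probability $x_j(e)-\beta/2$ and optional for $j$ with probability $\beta$. Otherwise it is fixed for $K$. By Lemma~\ref{lem:flow}(b) and (c), with high probability for every $j<K$ the fixed edges and some optional edges form a graph $H_j$ with degrees $f_j$. The remaining edges form a graph $H_K$ with degrees $f_K$.

Every $H_j$ contains a set of independently chosen edges with probabilities at least $\rho/(4K)$, and is contained in such a set with probabilities at most $2x_j(e)$. For $u\in T_j$, the lightness of $|\xi_j-\one_{T_j}|$ gives $\sum_{v\notin T_j}x_j(uv)=O(\rho)|C_j|$, while $f_j(u)\ge(1-O(\rho))|C_j|$. Therefore, with high probability,
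\begin{itemize}
\item[(i)] $H_j[T_j]$ is an $\Omega(\rho L/K)$-expander;
\item[(ii)] $H_j[T_j]$ has minimum degree at least $(1-\ell^{-250})|C_j|$; and
\item[(iii)] every vertex of $V$ has $\Omega(\rho\Delta/K)$ neighbors in $T_j$ in the graph $H_j$.
\end{itemize}

\subsection{Completing each class}
Let $G_j$ consist of $H_j$ and the edges with colors in $C_j$. These multigraphs partition the edges of $G$, and $G_j$ is $|C_j|$-regular and spanning.

Apply Lemma~\ref{lem:shrink} to the frame $(G_j,H_j)$ with $H'=H_j[T_j]$, $\theta=\delta^2$, and $h=\Delta/L$. We have $|C_j|\ge\theta^{-8}$. By (iii), the vertices of $V$ have sufficient reach. By \eqref{eq:reach}, a vertex of reach less than $\theta|C_j|$ has fewer than $\delta\Delta$ neighbors in $I$, and by the definition of a core each vertex of $V$ has at most $h$ such neighbors. So $(G_j,H_j[T_j])$ has an outer coloring. By (i), (ii), and Proposition~\ref{prop:thin}, $G_j$ can be colored with the colors of $C_j$. This proves Theorem~\ref{thm:core}.

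\section{A Parity Test for Edge Coloring}\label{sec:alg}

It remains to deduce Theorems~\ref{thm:time} and~\ref{thm:compress}. Let $L$ be as in Theorem~\ref{thm:core}, and put $\kappa=2^{-\psi}$ and $\delta=\kappa/(6L)$.

\subsection{Finding the cores}

\begin{Lem}\label{lem:decomp}
In a $\Delta$-regular graph on $n$ vertices one can find, in polynomial time, disjoint $(L,\delta)$-cores such that all but $n\cdot2^{O(\psi)}$ edges lie inside a core.
\end{Lem}
\begin{proof}
Maintain disjoint nonempty vertex sets, starting with the set of all vertices. For a current set $I$, apply the first rule that is available.
\begin{itemize}
\item[(A)] Discard a vertex with fewer than $\Delta/4$ neighbors in $I$.
\item[(B)] Discard a vertex that violates condition (c) for a core.
\item[(C)] Split $I$ along a cut with $O(L\ell)$ edges per vertex of its smaller side.
\end{itemize}
For (C) we use the algorithm of Leighton and Rao \cite{LR}, which finds such a cut or certifies that $G[I]$ is an $L$-expander. The sets that remain at the end are cores. A vertex is on the smaller side of at most $\ell$ splits, so the splits cut $x=O(L\ell^2n)$ edges in total.

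Give a set $I$, and each vertex discarded from it, the \emph{level} $\lfloor\log_{1/\kappa}(n/|I|)\rfloor$. Let $a_j$ and $b_j$ count the vertices discarded at level $j$ by (A) and (B), and put
\[
u_j=2x/\Delta+\sum_{i<j}(a_i+b_i).
\]
An edge that leaves a set of level $j$ either was cut by a split or leads to a vertex discarded from a superset, at level at most $j$.

A vertex discarded by (A) has more than $3\Delta/4$ such edges and creates fewer than $\Delta/4$. Hence
\[
\tfrac34a_j\le u_j+\tfrac14a_j+b_j .
\]
A vertex discarded from $I$ by (B) has more than $\Delta/L$ edges to outside vertices $z$ with fewer than $\delta\Delta$ neighbors in $I$. Suppose that $z$ was discarded from a set of level $j$. Consider the later subsets of level $j$ in which $z$ has fewer than $\delta\Delta$ neighbors. The maximal ones are disjoint, so there are at most $1/\kappa$ of them. Thus $z$ accounts for at most $\delta\Delta/\kappa=\Delta/(6L)$ of these edges at level $j$, and
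\[
b_j/L\le u_j+(a_j+b_j)/(6L).
\]

The two inequalities give $u_{j+1}=O(L)u_j$. There are $O(\ell/\psi)$ levels, so the number of edges outside the cores is at most $x\cdot O(L)^{O(\ell/\psi)}=n\cdot2^{O(\psi)}$.
\end{proof}

\subsection{The algorithm}
Suppose first that $G$ is $\Delta$-regular. If $n$ is bounded or $\Delta<\delta^{-20}=2^{O(\psi)}$, output $F=G$ and no sets. Otherwise compute the cores $I_1,\ldots,I_q$ of Lemma~\ref{lem:decomp}, and let $F$ be $G$ with the edges inside the cores deleted.

A $\Delta$-edge-coloring of $G$ restricts to a coloring of $F$ that satisfies the parity conditions, because the vertices of $I_i$ at which a color is missing in $F$ are matched by that color inside $I_i$.

Conversely, take a coloring of $F$ that satisfies the parity conditions. For each core and each color, add an arbitrary perfect matching of new edges on the vertices of the core that miss this color. The result is a $\Delta$-regular multigraph with a $\Delta$-edge-coloring; in particular, $n$ is even. Now replace the new edges inside $I_1$ by the edges of $G[I_1]$. The multigraph is still regular, $I_1$ is a core of it, and the edges outside $G[I_1]$ are colored. By Theorem~\ref{thm:core} it has a $\Delta$-edge-coloring. Repeating this for $I_2,\ldots,I_q$ gives a coloring of $G$.

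This proves Theorem~\ref{thm:compress} for regular graphs. For Theorem~\ref{thm:time}, try all $\Delta^{|E(F)|}=2^{n\cdot2^{O(\psi)}}$ assignments of colors to the edges of $F$, in polynomial space. Answer $\Delta$ if one of them is proper and satisfies the parity conditions, and $\Delta+1$ otherwise.

\subsection{Irregular graphs}
Graphs with $\Delta<16$ need no compression. The next lemma extends both theorems to all other graphs. Its proof combines de Werra's balancing argument \cite{deWerra} with a completion in the style of Ryser \cite{Ryser}.

\begin{Lem}
Given an $n$-vertex graph $G$ with $\Delta\ge16$, one can construct in polynomial time a $\Delta$-regular graph on $O(n\log n)$ vertices that contains $G$ and has a $\Delta$-edge-coloring if $G$ does.
\end{Lem}
\begin{proof}
Let $h=\lfloor\Delta/2\rfloor$ and $t=\Delta-h$. The \emph{deficiency} of a vertex is $\Delta$ minus its degree. For $k\le h$ and $k\le j\le\Delta$, deleting a $k$-regular subgraph on $j+j$ vertices from $K_{\Delta,\Delta}$ leaves a colorable graph with $2j$ deficient vertices, all of deficiency $k$. By adding such a \emph{pad} we can raise any even number of vertices of deficiency $k$ to a multiple of $t$, or of $h$.

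First take eight copies of $G$. Join the copies of each vertex by at most seven disjoint perfect matchings of $K_8$, so that all deficiencies become multiples of $8$. Coloring the copies alike shows that colorability is preserved.

Next we make all deficiencies $0$ or $h$. Write each deficiency as a sum of \emph{parts} that are powers of two in $[8,h]$, using the largest power at most three times and the others at most once. Treat the three uses of the largest power as different types, so that a vertex has at most one part of each of $O(\log\Delta)$ types. After padding, group the parts of each type into \emph{blocks} of $t$. For a block of parts of size $k$, add $k$ new vertices and join them to all $t$ owners of these parts.

To color the new edges, temporarily identify the new vertices of each block. Give the new edges at each owner its missing colors. Among all colorings that are proper except at the identified vertices, take one that minimizes the sum of the squared color counts at those vertices. Suppose that two counts at some block differ by at least $3$, and consider the component of that block in these two colors. Recolor it alternately along trails that pair up its odd vertices, or, if there are none, along an Euler tour that starts at the block. This decreases the sum. So every color occurs at most $kt/\Delta+2\le k$ times at a block. K\H{o}nig's theorem, applied to the incidence graph of owners and colors, now distributes the edges properly among the $k$ new vertices.

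Finally, pad again, split the deficient vertices into sets $W$ of size $h$, and take a second copy of the whole graph. For each $W$ add sets $Y$ and $X$ of $h$ and $t$ new vertices, and join $Y$ completely to $W\cup X$. Do the same in the second copy, and join $X$ completely to its counterpart $X'$. The graph is now $\Delta$-regular and has $O(n\log n)$ vertices.

Color the two copies alike, and suppose that color $c$ is missing at $m_c$ vertices of $W$. The numbers $t-h+m_c$ lie in $[0,t]$ and sum to $t^2$. List the edges $(i,i+s\bmod t)$ between $X$ and $X'$ in order of $s$ and then $i$. Cut the list into segments of these lengths, those of length $t$ first. Each segment is a matching, and we give it the corresponding color. Now every color is missing at $h$ vertices of $W\cup X$, and each of these vertices misses $h$ colors. By K\H{o}nig's theorem these incidences split into $h$ perfect matchings, which color the edges at the $h$ vertices of $Y$. The second copy is treated in the same way.
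\end{proof}

\end{document}
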